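\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{Degenerations of split vector bundles and morphisms from
projective spaces to affine grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\XX_n$ be the affine grassmannian of $SL(n)$ over $\C$. S.~Kumar
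conjectured that for all $n\geq 2$ every morphism $\P^{n+1}\to\XX_n$ is
constant. In terms of vector bundles, the trivial bundle of rank $n$ on
$\P^{n+1}$ should have no non-trivial specialization. We disprove the
conjecture by constructing a non-constant morphism $\P^4\to\XX_3$. More
generally, we show that for every $a\geq 0$ the bundle
$\OO(-a)\oplus\OO\oplus\OO(a)$ on $\P^4$ specializes to an indecomposable
bundle. The families come from Horrocks' bundle on $\P^5$, in which one
coordinate is given degree zero and is used as the parameter. The case
$n=2$, which is a form of the Koll\'ar--Peskine problem, remains open.

2020 AMS Subject Classification: Primary 14J60, 14M15, Secondary 14D06, 14M10.
\end{abstract}

\section{Introduction}

In the 1980's J.~Koll\'ar and C.~Peskine asked whether a smooth curve in
complex projective $3$-space which is a limit of complete intersections is
itself a complete intersection, see \cite[p.~278]{BC} and \cite{EH}. Serre's
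construction turns this into a question on vector bundles: can a direct sum
of two line bundles on $\P^3$ specialize to an indecomposable bundle? In
positive characteristic it can, as N.~Mohan Kumar showed in \cite{MK}.
Further degenerations of low rank in positive characteristic were found by
Mohan Kumar, C.~Peterson and A.~P.~Rao, \cite{KPR}. Over $\C$ the question
is open.

In \cite{K} S.~Kumar connected the problem with the geometry of the
ind-varieties
\[
\XX_n:=SL\big(n,\C((t))\big)\big/SL\big(n,\C[[t]]\big).
\]
He proved that the trivial bundle of rank two on a projective variety $X$
has a non-trivial degeneration with trivial determinant precisely when there
is a non-constant morphism $X\to\XX_2$. He then proposed the following
statement for arbitrary rank, \cite[Conjecture 3.5]{K}.

\medskip
\noindent{\bf Conjecture (S.~Kumar).} {\em For any $n\geq 2$, every morphism
$\P^{n+1}\to\XX_n$ is constant.}
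\medskip

The dimension $n+1$ is a natural threshold. For even $n$ the null correlation
bundle gives a non-constant morphism $\P^n\to\XX_n$, as we recall in
Section 5. On the other hand, a non-constant morphism $\P^{n+1}\to\XX_n$
yields a non-split bundle of rank $n$ on the $(n+2)$-dimensional variety
$\P^{n+1}\times\A^1$, and in characteristic zero very few constructions
reach rank two less than the dimension.

We show that the conjecture fails for $n=3$. Our main result
(Theorem \ref{main}) provides, for each $a\geq 0$, a family $\{\EE_t\}$ of
vector bundles of rank three on $\P^4$ with
\[
\EE_t\simeq\OO(-a)\oplus\OO\oplus\OO(a)\quad\text{for } t\neq 0,
\qquad \EE_0 \text{ indecomposable}.
\]
For $a=0$ this gives a non-constant morphism $\P^4\to\XX_3$
(Corollary \ref{kumar}). To our knowledge these are the first examples in
characteristic zero of a direct sum of fewer than $N$ line bundles on $\P^N$
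specializing to an indecomposable bundle.

The construction uses the bundle of rank three on $\P^5$ discovered by
G.~Horrocks, \cite{H}. Horrocks also observed that its symmetries allow one
to pull it back by six forms of unequal positive degrees. The resulting
bundles on $\P^5$ were studied by V.~Ancona and G.~Ottaviani, \cite{AO}.
We pass to the boundary of the cone of admissible degrees, where exactly one
of the six degrees is zero. The idea of using one variable of a bundle
construction as a deformation parameter occurs already in \cite{MK} and
\cite{KPR}. Our contribution is to apply it to Horrocks' bundle, to show that
one point of the boundary gives a trivial general member, and to prove that
the special member is indecomposable.

In Section 4 we apply the theorem to complete intersection curves in $\P^4$
and to the variety $\P^4\times\P^2$. We do not settle the conjecture for
$n=2$ or for $n\geq 4$, and we comment on these cases in Section 5.

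\section{Preliminary results}

\subsection{Notation}

All varieties and vector bundles are algebraic and defined over $\C$.
A vector bundle {\em splits} if it is a direct sum of line bundles. The dual
of $E$ is $E^*$, and its fiber at $v$ is $E_v$. For a coherent sheaf $E$ on
$\P^N$ we put $H^i_*(E):=\bigoplus_{k\in\Z}H^i(E(k))$. The coordinate on
$\A^1$ is $t$. If $\EE$ is a vector bundle on $\P^N\times\A^1$, then $\EE_t$
is its restriction to $\P^N\times\{t\}$.

For a vector space $V$ we set $V^\circ:=V\setminus\{0\}$. Let $\C^*$ act on
$\C^{N+1}$ by homotheties. For any variety $S$, a $\C^*$-equivariant vector
bundle on $(\C^{N+1})^\circ\times S$ descends to a vector bundle on
$\P^N\times S$. The trivial line bundle on whose fiber $\C^*$ acts with
weight $w$ descends to $\OO(w)$.

\subsection{Degenerations and the affine grassmannian}

The points of $\XX_n$ are the lattices in $\C((t))^n$ whose $n$-th exterior
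power is $\C[[t]]$. The ind-variety $\XX_n$ is the union of the projective
varieties $\XX_n^{(m)}$, $m\geq 0$, where $\XX_n^{(m)}$ consists of the
$t$-stable subspaces of dimension $nm$ in $t^{-m}\C[t]^n/t^m\C[t]^n$.
The next lemma is standard; for $n=2$ see \cite[Section 2]{K}.

\begin{lemma}\label{lattice}
Let $\EE$ be a vector bundle of rank $n$ on $\P^N\times\A^1$ which is trivial
on $\P^N\times(\A^1\setminus\{0\})$. If $\EE_0$ is not trivial, there is a
non-constant morphism $\P^N\to\XX_n$.
\end{lemma}

\begin{proof}
The line bundle $\det\EE$ is trivial, since $\Pic(\P^N\times\A^1)=\Pic(\P^N)$.
Let $s_1,\dots,s_n$ be a basis of $\EE$ over $t\neq 0$. Then
$s_1\wedge\dots\wedge s_n$ differs from a generator of $\det\EE$ by a unit of
$\C[t,t^{-1}]$. After rescaling $s_1$ we can assume that it generates
$\det\EE$.

Let $\FF$ be the trivial bundle on $\P^N\times\A^1$ with basis
$s_1,\dots,s_n$. For large $m$ we have
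\[
t^m\FF\subset\EE\subset t^{-m}\FF .
\]
Both inclusions are isomorphisms for $t\neq 0$, so they stay injective on
every line $\{x\}\times\A^1$. Hence their cokernels are flat over $\P^N$.
The cokernels are killed by $t^{2m}$, so they are vector bundles on $\P^N$.
Each of them has rank $nm$, because each inclusion has determinant $t^{nm}$.
Thus $\EE/t^m\FF$ is a $t$-stable subbundle of rank $nm$ in the trivial
bundle $t^{-m}\FF/t^m\FF$, and it defines a morphism $\P^N\to\XX_n^{(m)}$.

If this morphism is constant, then $\EE=\OO_{\P^N}\ot_\C L$ for a
$\C[t]$-submodule $L\subset t^{-m}\C[t]^n$. Since $L$ is free, $\EE_0$ is
then trivial.
\end{proof}

\subsection{Equivariant bundles and a coordinate of weight zero}

Let $V$ be a vector space with coordinates $t,u_0,\dots,u_N$, and let $\C^*$
act on $V$ by
\[
c\cdot(t,u_0,\dots,u_N)=(t,c^{w_0}u_0,\dots,c^{w_N}u_N),
\]
where all $w_i$ are positive. The morphism
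\begin{equation}\label{psi}
\psi:\C^{N+1}\times\A^1\longrightarrow V,\qquad
(z_0,\dots,z_N,t)\longmapsto(t,z_0^{w_0},\dots,z_N^{w_N})
\end{equation}
is $\C^*$-equivariant, and $\psi^{-1}(0)$ is the single point $z=0$, $t=0$.
If $F$ is a $\C^*$-equivariant vector bundle on $V^\circ$, the restriction of
$\psi^*F$ to $(\C^{N+1})^\circ\times\A^1$ therefore descends to a vector
bundle on $\P^N\times\A^1$. We denote this bundle by $\EE(F)$.

\begin{propn}\label{general}
Let $d_1,\dots,d_r$ be the weights of $\C^*$ on the fiber of $F$ at the fixed
point $(1,0,\dots,0)$. Then the restriction of $\EE(F)$ to
$\P^N\times(\A^1\setminus\{0\})$ is isomorphic to $\bigoplus_j\OO(d_j)$.
\end{propn}

\begin{proof}
The morphism $\psi$ maps all of the affine variety
$Y:=\C^{N+1}\times(\A^1\setminus\{0\})$, including the locus $z=0$, into
$V^\circ$. Put $A:=\C[t,t^{-1}]$. The sections of $\psi^*F$ over $Y$ form a
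finitely generated graded projective module $P$ of rank $r$ over
$A[z_0,\dots,z_N]$, where $A$ has degree zero and each $z_i$ has degree one.

The graded $A$-module $P/(z_0,\dots,z_N)P$ is projective of rank $r$. As $A$
is a principal ideal domain, it has a homogeneous basis. Lift this basis to
homogeneous elements of $P$. By the graded Nakayama lemma the $r$ lifts
generate $P$, and hence they form a basis of $P$. So $\psi^*F|_Y$ is
equivariantly isomorphic to $Y\times W$ for a representation $W$ of $\C^*$.
Looking at the point $z=0$, $t=1$, we see that the weights of $W$ are
$d_1,\dots,d_r$.
\end{proof}

\subsection{The Horrocks bundle}\label{horrocks}

We recall the construction of \cite{H}, with proofs of the properties which
we use. Let $V=\C^6$ have the basis $e_1,e_2,e_3,f_1,f_2,f_3$. Let $\omega$
be the symplectic form such that $\omega(e_i,f_j)=\delta_{ij}$ and the
subspaces
\[
L_+:=\spn\{e_1,e_2,e_3\},\qquad L_-:=\spn\{f_1,f_2,f_3\}
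\]
are Lagrangian. We write points of $V$ as $v=\sum_i(x_ie_i+y_if_i)$.

Let $\mathcal N$ be the symplectic bundle of rank four on $V^\circ$ with
fibers $\mathcal N_v=v^\perp/\C v$, and set
\[
\Lambda:=\ker\big(\omega:\wedge^2\mathcal N\to\OO\big).
\]
The form $\omega$ trivializes $\wedge^4\mathcal N$, so the exterior product
is a non-degenerate symmetric form on $\wedge^2\mathcal N$. The subbundle
$\Lambda$ is the orthogonal complement of the bivector inverse to $\omega$,
and this bivector has non-zero square. Thus $\Lambda$ has rank five and
carries a non-degenerate symmetric form $(\ ,\ )$.

Denote by $\iota_v$ the contraction with the linear form $\omega(v,\cdot)$.
The bivectors $\iota_v(e_1\wedge e_2\wedge e_3)$ and
$\iota_v(f_1\wedge f_2\wedge f_3)$ lie in $\wedge^2v^\perp$. Their images
$\sigma_+(v)$ and $\sigma_-(v)$ in $\wedge^2\mathcal N_v$ define two sections
$\sigma_\pm$ of $\wedge^2\mathcal N$. Put
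\[
\alpha:=\sigma_++\sigma_-,\qquad \beta:=\sigma_+-\sigma_- .
\]

\begin{lemma}\label{monad}
The sections $\alpha$ and $\beta$ lie in $\Lambda$, have no zeros on
$V^\circ$, and satisfy $(\alpha,\beta)=0$.
\end{lemma}

\begin{proof}
If $v\in L_\pm$, then $\sigma_\pm(v)=0$. If $v\notin L_\pm$, then
$L_\pm\cap v^\perp$ is an isotropic plane which does not contain $v$. It maps
isomorphically onto a Lagrangian plane $\Pi_\pm\subset\mathcal N_v$, and
$\sigma_\pm(v)$ generates $\wedge^2\Pi_\pm$. Hence $\sigma_\pm$ is a section
of $\Lambda$ which vanishes exactly on $L_\pm$, and
$(\sigma_\pm,\sigma_\pm)=0$. The last equality gives $(\alpha,\beta)=0$.

Suppose that $\alpha(v)=0$ or $\beta(v)=0$. Since $L_+\cap L_-=0$, the
vectors $\sigma_\pm(v)$ are not both zero. So they are both non-zero and
proportional, and $\Pi_+=\Pi_-$. The preimage of this plane in $v^\perp$ has
dimension three. But it contains the four-dimensional space
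$(L_+\cap v^\perp)\oplus(L_-\cap v^\perp)$, which is a contradiction.
\end{proof}

By Lemma \ref{monad},
\[
B:=\beta^\perp/\OO\alpha
\]
is a vector bundle of rank three on $V^\circ$, where $\beta^\perp$ is taken
in $\Lambda$. This is the {\em Horrocks bundle}.

Let $SL(3)$ act on $L_+$ by the standard representation and on $L_-$ by the
dual one. This action preserves $\omega$, $e_1\wedge e_2\wedge e_3$ and
$f_1\wedge f_2\wedge f_3$. The group
\[
\Gamma:=SL(3)\times\C^*
\]
acts on $V^\circ$ by $(g,c)\cdot v=c\,gv$. We lift this action to
$\mathcal N$ by letting $(g,c)$ act as the map
$\mathcal N_v\to\mathcal N_{gv}=\mathcal N_{cgv}$ induced by $g$. Then
$\Gamma$ preserves $\Lambda$ and its symmetric form. Moreover
$g\,\sigma_\pm(v)=c^{-1}\sigma_\pm(c\,gv)$, so $\Gamma$ preserves the line
subbundles $\OO\alpha$ and $\OO\beta$. Consequently $B$ is
$\Gamma$-equivariant.

\begin{lemma}\label{fibers}
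Let $\{i,j,k\}=\{1,2,3\}$, and let $v=e_i$ or $v=f_i$.

a) The subgroup $SL(2)\subset SL(3)$ which fixes $e_i$ and preserves
$\spn\{e_j,e_k\}$ fixes $v$, and $B_v$ is its adjoint representation.

b) If a one-parameter subgroup
$c\mapsto\big(\diag(c^{a_1},c^{a_2},c^{a_3}),c^{\delta}\big)$ of $\Gamma$
fixes $v$, then its weights on $B_v$ are $a_j-a_k$, $0$, $a_k-a_j$.
\end{lemma}

\begin{proof}
The classes of $e_j,e_k,f_j,f_k$ form a basis of $\mathcal N_v$. A basis of
$\Lambda_v$ consists of $e_j\wedge e_k$, $f_j\wedge f_k$, and the three
vectors
\begin{equation}\label{basis}
e_j\wedge f_k,\qquad e_j\wedge f_j-e_k\wedge f_k,\qquad e_k\wedge f_j .
\end{equation}
The first two basis vectors are isotropic, pair non-trivially with each
other, and are orthogonal to the vectors (\ref{basis}). Up to sign,
$\alpha(v)$ and $\beta(v)$ both equal $f_j\wedge f_k$ if $v=e_i$, and both
equal $e_j\wedge e_k$ if $v=f_i$. In either case the classes of the vectors
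(\ref{basis}) form a basis of $B_v$. This implies a) and b).
\end{proof}

\section{The case of rank three bundles on $\P^4$}

\begin{thm}\label{main}
For every integer $a\geq 0$ there is a vector bundle $\EE$ of rank three on
$\P^4\times\A^1$ with the following properties.

a) The restriction of $\EE$ to $\P^4\times(\A^1\setminus\{0\})$ is isomorphic
to $\OO(-a)\oplus\OO\oplus\OO(a)$.

b) The bundle $\EE_0$ is indecomposable.
\end{thm}

The case $a=0$, combined with Lemma \ref{lattice}, disproves Kumar's
conjecture.

\begin{cor}\label{kumar}
There exists a non-constant morphism $\P^4\to\XX_3$.
\end{cor}

The parameter $t$ will be the coordinate $x_1$. To prove b) we study $B$ on
the hyperplane $H:=\{x_1=0\}\subset V$. Set
\[
M:=H^0(H^\circ,B),\qquad M':=H^0(H^\circ,B^*).
\]
For $m\in M$ and $m'\in M'$, the regular function $\langle m,m'\rangle$ on
$H^\circ$ extends to a polynomial on $H$.

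\begin{lemma}\label{trace}
For all $m\in M$ and $m'\in M'$, the polynomial $\langle m,m'\rangle$
vanishes at the origin.
\end{lemma}

\begin{proof}
Embed $GL(2)$ in $SL(3)$ by $h\mapsto\diag\big((\det h)^{-1},h\big)$. The
reductive group $\Gamma_0:=GL(2)\times\C^*\subset\Gamma$ preserves $H$, so
$M$ and $M'$ are rational representations of $\Gamma_0$. The bilinear form
\[
b:M\times M'\to\C,\qquad b(m,m'):=\langle m,m'\rangle(0)
\]
is $\Gamma_0$-invariant. As $B$ has rank three, every $4\times 4$ matrix of
the form $\big(\langle m_i,m'_j\rangle\big)$ has determinant zero. Hence the
rank $\rho$ of $b$ is at most three. We assume that $\rho>0$ and derive a
contradiction.

Choose $\Gamma_0$-stable complements $W\subset M$ and $W'\subset M'$ to the
left and right kernels of $b$. They have dimension $\rho$, and $b$ pairs them
perfectly. Let $m_1,\dots,m_\rho$ and $m'_1,\dots,m'_\rho$ be bases of $W$
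and $W'$ consisting of eigenvectors of the factor $\C^*$. This factor acts on
$H$ by homotheties, so $\det\big(\langle m_i,m'_j\rangle\big)$ is a
homogeneous polynomial. It does not vanish at the origin, hence it is a
non-zero constant. It follows that the evaluation map
\begin{equation}\label{ev}
W\longrightarrow B_v
\end{equation}
is injective for every $v\in H^\circ$. This map commutes with the stabilizer
of $v$ in $\Gamma_0$.

First take $v=f_1$. By Lemma \ref{fibers} a), the target of (\ref{ev}) is the
adjoint representation of $SL(2)\subset GL(2)$, which is irreducible.
Therefore $\rho=3$, and as a representation of $GL(2)$ the space $W$ is the
tensor product of $\mathfrak{sl}(2)$ with a character. In particular, the
weights on $W$ of the one-parameter subgroup
\[
\gamma(c):=\big(\diag(c,1,c^{-1}),1\big)\in\Gamma_0,
\]
which corresponds to $h=\diag(1,c^{-1})$, are three consecutive integers.

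Now take $v=e_2$. This point of $H^\circ$ is fixed by $\gamma$, and
(\ref{ev}) is an isomorphism because $\rho=3$. By Lemma \ref{fibers} b), the
weights of $\gamma$ on $B_{e_2}$ are $-2,0,2$. These are not consecutive, and
we have reached a contradiction.
\end{proof}

\noindent{\em Proof of Theorem \ref{main}}.
Choose positive integers $p,q$ with $p-q=a$. Let $\C^*$ act on $V^\circ$ and
on $B$ through the one-parameter subgroup
\[
c\longmapsto\big(\diag(c^{-p-q},c^{p},c^{q}),\,c^{p+q}\big)\in\Gamma .
\]
It multiplies the coordinates of $v$ by the following powers of $c$:
\[
\begin{array}{cccccc}
x_1 & x_2 & x_3 & y_1 & y_2 & y_3\\ \hline
0 & 2p+q & p+2q & 2p+2q & q & p
\end{array}
\]
One weight is zero and the other five are positive. So we can form the
morphism (\ref{psi}), which in the coordinates $(x_1,x_2,x_3,y_1,y_2,y_3)$
reads
\[
\psi(z,t)=\big(t,\ z_0^{2p+q},\ z_1^{p+2q},\ z_2^{2p+2q},\ z_3^{q},\
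z_4^{p}\big).
\]
We put $\EE:=\EE(B)$.

a) By Lemma \ref{fibers} b), the weights of $\C^*$ on $B_{e_1}$ are $p-q$,
$0$ and $q-p$. The claim follows from Proposition \ref{general}.

b) The restriction $\psi_0:\C^5\to H$ of $\psi$ to $t=0$ is finite and flat,
and $\psi_0^{-1}(H^\circ)=(\C^5)^\circ$. The pull-back of $\EE_0$ to
$(\C^5)^\circ$ is $\psi_0^*B$. By flat base change, the modules of global
sections of $\psi_0^*B$ and of its dual are
\[
M\ot_{\C[H]}\C[z_0,\dots,z_4]\quad\text{and}\quad
M'\ot_{\C[H]}\C[z_0,\dots,z_4].
\]
Lemma \ref{trace} now shows that the pairing of any section of $\psi_0^*B$
with any section of its dual is a polynomial vanishing at $z=0$.

Suppose that $\EE_0$ is decomposable. Since its rank is three, it has a
direct summand $\OO(k)$. The pull-back of $\OO(k)$ to $(\C^5)^\circ$ is
trivial. Hence there are sections of $\psi_0^*B$ and of its dual whose
pairing equals $1$, which is impossible. \qed

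\medskip

For the counterexample one can take $p=q=1$, so that
\[
\psi(z,t)=(t,z_0^3,z_1^3,z_2^4,z_3,z_4).
\]
In this case the non-triviality of $\EE_0$ is visible on the line
$l:=\{z_0=z_1=z_2=0\}$, which gives a proof of Corollary \ref{kumar}
independent of Lemma \ref{trace}. Over $l\times\{0\}$ we have
$v=z_3f_2+z_4f_3\in L_-$, so $\alpha(v)=\beta(v)=\sigma_+(v)$. The fiber
$\mathcal N_v$ is the direct sum of the mutually dual Lagrangian planes
$\Pi_+$ and $L_-/\C v$. Since $\sigma_+(v)$ generates $\wedge^2\Pi_+$, the
fiber $B_v$ is the space of traceless endomorphisms of $\Pi_+$. The plane
$\Pi_+$ is spanned by $e_1$, which has weight $-2$, and by the invariant
section $z_4e_2-z_3e_3$. Thus the planes $\Pi_+$ form the bundle
$\OO_l(-2)\oplus\OO_l$, and
\[
\EE_0|_l\simeq\OO_l(-2)\oplus\OO_l\oplus\OO_l(2).
\]

\section{Degenerations of curves and of products}

\subsection{Complete intersection curves in $\P^4$}

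Passing to zero loci of sections, we obtain a statement in the original
language of Koll\'ar and Peskine. We use the theorem of E.~G.~Evans and
P.~Griffith, \cite{EG}: a vector bundle $E$ of rank $r<N$ on $\P^N$ with
$H^i_*(E)=0$ for $1\leq i\leq r-1$ splits.

\begin{propn}\label{curves}
Fix $a\geq 0$. For every sufficiently large $d$ there are an open
neighborhood $U\subset\A^1$ of $0$ and a smooth family
$\CC\subset\P^4\times U$ of connected projective curves over $U$, such that
$\CC_t$ is a complete intersection of type $(d-a,d,d+a)$ for $t\neq 0$, while
$\CC_0$ is not arithmetically Cohen--Macaulay.
\end{propn}

\begin{proof}
Let $\EE$ be as in Theorem \ref{main}, and put $E:=\EE_0$. Choose $k_0$ such
that $H^i(E(k))=H^i(E^*(k))=0$ for $i=1,2$ and $|k|>k_0$. Let
$d>\max(a,2k_0)$ be so large that $E(d)$ is generated by global sections and
$H^1(\P^4\times\A^1,\EE(d))=0$.

A general section $s_0$ of $E(d)$ is transversal to the zero section. Its
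zero locus is non-empty, since $c_3(E(d))=d(d^2-a^2)\neq 0$. Extend $s_0$ to
a section of $\EE(d)$, and let $\CC$ be the zero scheme of the extension.
The projection $\CC\to\A^1$ is proper, and it is smooth of relative dimension
one along $\CC_0$. So it is smooth of relative dimension one over a
neighborhood $U$ of $0$. By Theorem \ref{main} a), the curves $\CC_t$ with
$0\neq t\in U$ are complete intersections of the required type. They are
connected, and hence so is $\CC_0$.

Let $\II$ be the ideal sheaf of $\CC_0$ in $\P^4$. As $\det E$ is trivial,
the Koszul complex of $s_0$ is
\[
0\to\OO(-3d)\to E(-2d)\to E^*(-d)\to\II\to 0 .
\]
Line bundles on $\P^4$ have no cohomology in degrees $1$, $2$, $3$. Therefore
we get, for each $k$, an exact sequence
\begin{multline*}
H^1(E(k-2d))\to H^1(E^*(k-d))\to H^1(\II(k))\\
\to H^2(E(k-2d))\to H^2(E^*(k-d)).
\end{multline*}
Since $d>2k_0$, the first and the last map are zero: for each of them the
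source or the target vanishes. If $\CC_0$ were arithmetically
Cohen--Macaulay, we would have $H^1_*(\II)=0$, and hence
$H^1_*(E^*)=H^2_*(E)=0$. By Serre duality also $H^2_*(E^*)=0$. Then $E^*$
would split by the Evans--Griffith theorem, contrary to
Theorem \ref{main} b).
\end{proof}

\subsection{The product $\P^4\times\P^2$}

\begin{propn}
There is a smooth projective morphism $Z\to\A^1$ such that
$Z_t\simeq\P^4\times\P^2$ for $t\neq 0$ and $Z_0\not\simeq\P^4\times\P^2$.
\end{propn}

\begin{proof}
Take $Z:=\P(\EE)$, where $\EE$ is the bundle of Theorem \ref{main} for $a=0$.
Up to an automorphism of $\P^4$, the first projection is the only morphism of
$\P^4\times\P^2$ onto $\P^4$ with connected fibers. So an isomorphism
$Z_0\simeq\P^4\times\P^2$ would make the projective bundle
$\P(\EE_0)\to\P^4$ trivial, and $\EE_0$ would split.
\end{proof}

\section{Conclusion}

Let $N(n)$ be the supremum of all $N$ for which a non-constant morphism
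$\P^N\to\XX_n$ exists. Kumar's conjecture says that $N(n)\leq n$, and we have
proved that $N(3)\geq 4$.

For even $n$ the same method gives $N(n)\geq n$. Take the bundle $\mathcal N$
with fibers $v^\perp/\C v$ on a punctured symplectic space of dimension
$n+2$. Let $g_c$ multiply $e_1$ by $c^{-1}$, multiply $f_1$ by $c$, and fix
the other vectors of a symplectic basis, and let $c\in\C^*$ act by
$v\mapsto c\,g_cv$. By Proposition \ref{general}, the bundle
$\EE(\mathcal N)$ on $\P^n\times\A^1$ is trivial for $t\neq 0$. For $t=0$ the
vector $f_1$ lies in $v^\perp$ and defines a non-zero map
$\OO(1)\to\EE(\mathcal N)_0$, so Lemma \ref{lattice} applies. We do not know
whether $N(n)>n$ for any $n\neq 3$, nor whether $N(n)$ is finite.

The most interesting remaining case is $n=2$, and
Proposition \ref{general} suggests where a counterexample could come from.
Suppose that $F$ is an indecomposable bundle of rank two on $\P^4=\P(V)$,
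equivariant under a linear action of $\C^*$ on $V$ whose smallest weight has
multiplicity one. After composing with homotheties we can assume that this
weight is zero. Then $\EE(F)$ is a family of bundles on $\P^3$ with split
general member. Its special member does not split. Otherwise, by faithful
flatness of $\psi_0$, the restriction of $F$ to a hyperplane would split, and
so would $F$ by Horrocks' restriction theorem,
\cite[Chapter I, Theorem 2.3.2]{OSS}. Any such $F$ would therefore answer the
Koll\'ar--Peskine question in the negative. The Horrocks--Mumford bundle
cannot be used in this way, since its group of symmetries is finite.

\end{document}
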